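\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dv}{div}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\simq}{\sim_{\Q}}

\title[Calabi--Yau varieties with $n$ sections]{Finitely many families of
polarized Calabi--Yau varieties with $n$ sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A big divisor on a Calabi--Yau variety with canonical singularities has either
no sections, or a number of sections that agrees with its volume up to a
factor depending only on the dimension. We prove this for arbitrary Weil
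divisors, and more generally on klt Calabi--Yau pairs of bounded index. It
follows that polarized Calabi--Yau $d$-folds with exactly $n\ge1$ sections form
a bounded family. The same argument extends Hensley's volume bound for lattice
polytopes to all varieties with $\Q$-effective anticanonical class.
\end{abstract}

\maketitle

\section{Introduction}

Does the number of sections of a divisor control its volume? We answer this
question in two settings, and we introduce them separately: Calabi--Yau
varieties first, then a class of varieties containing the toric ones.
Section~\ref{sec:prelim} sets up a language common to both and lists the
results we quote. The proofs are in Section~\ref{sec:thms}, and
Section~\ref{sec:comments} contains examples and open questions. All varieties
are complex and, unless they parametrize or form a family, projective.

\subsection{Introduction (for Calabi--Yau varieties)}

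A \emph{Calabi--Yau pair} is a klt pair $(X,B)$ with $K_X+B\simq0$. We say that
it has \emph{denominator $I$} if each of its log discrepancies that is smaller
than $1$ lies in $\frac1I\Z$. This holds if $I(K_X+B)$ is Cartier. It holds
with $I=1$ if $B=0$ and $X$ has canonical singularities, in particular if $X$
is a manifold with torsion canonical class.

\begin{theorem}\label{thm:CY}
For positive integers $d$ and $I$ there is a constant $C$ with the following
property. Let $(X,B)$ be a Calabi--Yau pair of dimension $d$ and denominator
$I$, and let $N$ be a big integral Weil divisor on $X$ with $h^0(X,N)\neq0$.
Then
\[
C^{-1}\vol(N)\ \le\ h^0(X,N)\ \le\ C\vol(N).
\]
\end{theorem}

The new statement is the left inequality. The right one follows quickly from
Birkar's effective birationality theorem. Both hypotheses are needed:
\begin{itemize}
\item Ample Weil divisors without sections on canonical Calabi--Yau threefolds
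have unbounded volume (Example~\ref{ex:kummer}).
\item Without a bound on $I$, so do ample Weil divisors with exactly one
section on surface pairs (Example~\ref{ex:triangle}).
\end{itemize}

Birkar proved that Calabi--Yau pairs with coefficients in a fixed finite set,
polarized by a nef and big integral divisor of bounded volume, form a bounded
family \cite[Corollary~1.6]{Bpol}. By Theorem~\ref{thm:CY}, the volume can be
replaced by the first value of the Hilbert function.

\begin{corollary}\label{cor:bounded}
Fix $d$, $I$ and $n$. The Calabi--Yau pairs of dimension $d$ and denominator
$I$ that carry a nef and big integral divisor $N$ with $1\le h^0(X,N)\le n$
form a bounded family.
\end{corollary}

\subsection{Introduction (for lattice polytopes)}

The volume of a lattice $d$-polytope with $n\ge1$ interior lattice points is
bounded in terms of $d$ and $n$ \cite{Hensley,LZ}, and the bound can be taken
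linear in $n$ \cite{Pikhurko}. On a resolution of the associated polarized
toric variety, the interior lattice points give a basis of $H^0(K+L)$. It
turns out that the torus action is irrelevant. It is enough to have an upper
bound for the canonical class.

\begin{theorem}\label{thm:adjoint}
For integers $d\ge1$ and $a\ge0$ there is a constant $C$ with the following
property. Let $X$ be a normal variety of dimension $d$, and let $L$ be a nef
and big Cartier divisor such that $aL-K_X$ is $\Q$-linearly equivalent to an
effective divisor. Let $\pi\colon Y\to X$ be a resolution. If
$h^0(Y,K_Y+\pi^*L)\ne0$, then
\[
L^d\ \le\ C\cdot h^0(Y,K_Y+\pi^*L).
\]
\end{theorem}

The singularities of $X$ are arbitrary. Toric varieties satisfy the hypothesis
with $a=0$.

\begin{corollary}\label{cor:antinef}
Fix $d$ and $n$. The pairs $(X,L)$, where $X$ is smooth of dimension $d$,
$-K_X$ is nef, and $L$ is ample with $1\le h^0(X,L)\le n$, form a bounded
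family.
\end{corollary}

Both theorems come from Proposition~\ref{prop:transfer}, which deduces the
inequality on $X$ from a property of its subvarieties of bounded volume. Those
subvarieties lie in finitely many birational families, and there the property
can be checked directly.

\subsection{Related Results}

For a nef and big line bundle $L$ on a manifold with $c_1=0$, Riemann--Roch
gives $h^0(L)\ge L^d/d!$ whenever the Todd classes pair nonnegatively with the
powers of $L$. This is the case for $d\le3$ by Miyaoka \cite{Miyaoka}, and for
hyperk\"ahler manifolds by Jiang \cite{Jiang}. Cao and Jiang \cite{CJ} study
the positivity problem for Calabi--Yau manifolds of higher dimension.
Theorem~\ref{thm:CY} gives the resulting inequality up to a constant, in every
dimension, as soon as there is one section. It uses no information on Chern
classes.

Other general results that we know of pass to a multiple of the divisor.
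K\"uchle \cite{Kuechle} bounds $h^0(K_X+rL)$ from below by the degree for $r$
large in terms of $d$. Birkar \cite{Bpol} shows that a bounded multiple of a
nef and big divisor on a Calabi--Yau pair is birational. We know of no earlier
bound for $\vol(N)$ in terms of $h^0(N)$ itself, linear or not, that covers
Calabi--Yau manifolds of all dimensions.

Several ingredients of the proof are borrowed. Cutting down log canonical
centres is the method of Angehrn and Siu \cite{AS}. Lifting sections from a
centre of small volume in a variety of large volume appears in work of Todorov
\cite{Todorov}, Broustet \cite{Broustet}, and Chen and Jiang \cite{ChenJiang}.
Comparing adjunction on a centre with the ramification of a covering family
comes from \cite[\S4]{HMX} and \cite[\S3]{Bcompl}. K\"uchle \cite{Kuechle}
counts sections with the help of many general points. The deepest input is
Birkar's descent theorem for nef divisors \cite{Bgen}.

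\section{Sub-pairs and their sections}\label{sec:prelim}

We use the terminology of \cite{KM}. Divisors have rational coefficients unless
they are called integral or Cartier. A \emph{model} of a variety $V$ is a
smooth projective variety with a birational morphism to $V$. If $V\subseteq Y$
and $V'$ is a model of $V$, we write $D|_{V'}$ for the pullback of a divisor
$D$ on $Y$. Pullbacks of the polarization $L$ are again denoted by $L$.

\subsection{Pointed triples}

A \emph{sub-pair} $(Y,\Gamma)$ is a pair whose boundary may have negative
coefficients. Put
\[
H(Y,\Gamma)=\{0\}\cup\{f\in\C(Y)^*\mid (Y,\Gamma-\dv f)\text{ is sub-klt}\}.
\]
If $\mu\colon W\to Y$ is a log resolution and
$K_W+\Gamma_W=\mu^*(K_Y+\Gamma)$, then
\begin{equation}\label{eq:H}
H(Y,\Gamma)=H^0(W,\lceil-\Gamma_W\rceil).
\end{equation}
Indeed, the coefficients of $\Gamma_W-\dv f$ are less than $1$ exactly when
$\dv f\ge\lfloor\Gamma_W\rfloor$, and then $\Gamma_W-\dv f$ is at most the klt
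boundary $\{\Gamma_W\}$. So $H(Y,\Gamma)$ is a finite-dimensional vector space.
It shrinks when $\Gamma$ grows.

A \emph{pointed triple} $(Y,\Gamma,L)$ consists of a smooth variety $Y$, a
sub-klt sub-pair $(Y,\Gamma)$, and a nef and big divisor
$L\simq-(K_Y+\Gamma)$. Thus $1\in H(Y,\Gamma)$. In the toric case $L$ is a
polytope, $H(Y,\Gamma)$ is spanned by its interior lattice points, and one of
these has been chosen as the origin.

\subsection{Exceptional centres}\label{sec:centres}

Let $X$ be normal, and let $\Delta\ge0$ with $K_X+\Delta$ $\Q$-Cartier. A
subvariety $V\subsetneq X$ is an \emph{exceptional centre} of $(X,\Delta)$ if
exactly one divisor $S$ over $X$ has log discrepancy $\le0$ and centre
containing $V$, and this $S$ has log discrepancy $0$ and centre $V$. If
$x\in V$ and $S$ is even the only divisor of log discrepancy $\le 0$ whose
centre contains $x$, we call $V$ \emph{exceptional at $x$}.

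The next statement is the Angehrn--Siu step \cite[6.1 and Theorem~6.8]{Kpairs}
followed by tie breaking \cite[Proposition~8.7.1]{Kadj}. (These give a divisor
numerically equivalent to a smaller multiple of $A$. One then adds a general
ample divisor avoiding $x$.)

\begin{theorem}\label{thm:cut}
Let $Y$ be smooth, $x\in Y$, $A$ ample, and $0\le\Delta\simq\lambda A$. Suppose
that either $V=Y$ and $\Delta=0$, or $V$ is exceptional at $x$ for
$(Y,\Delta)$. Let $k=\dim V\ge1$, and let $t\in\Q_{>0}$ satisfy
$(tA)^k\cdot V>k^k$. Then there is $0\le\Delta'\simq(\lambda+t)A$ such that
$(Y,\Delta')$ has a centre of dimension less than $k$ that is exceptional
at~$x$.
\end{theorem}

Let $V$ be an exceptional centre of $(X,\Delta)$ of positive dimension. On a
log resolution $\mu\colon W\to X$ write
$K_W+S+\Omega=\mu^*(K_X+\Delta)$. Given a model $V'$ of $V$, resolve
$S\dashrightarrow V'$ to a morphism $g\colon S'\to V'$, and give $S'$ the
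boundary crepant to $(S,\Omega|_S)$. For a prime divisor $P\subset V'$, let
$t_P$ be the log canonical threshold of $g^*P$ over the generic point of $P$.
It may be negative. The \emph{discriminant} and the \emph{moduli part} are
\[
B_{V'}=\sum_P(1-t_P)P,\qquad J_{V'}=(K_X+\Delta)|_{V'}-K_{V'}-B_{V'}.
\]
The definition makes sense for sub-pairs and depends only on their crepant
birational class. If we add to the boundary a $\Q$-Cartier divisor $G$ whose
support does not contain $V$, then $B_{V'}$ changes by $G|_{V'}$ and $J_{V'}$
stays the same.

\begin{theorem}[Kawamata's subadjunction; \cite{Kawamata},
{\cite[Theorem~0.2]{Ambro}}, {\cite[Theorem~8.6.1]{Kadj}}]\label{thm:subadj}
If $\Delta\ge0$, the pushforward of $B_{V'}$ to the normalization of $V$ is
effective. On all sufficiently high models $V'$, the divisor $J_{V'}$ is nef.
\end{theorem}

\subsection{Birkar's theorems}

We need the following special cases of two results of Birkar.

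\begin{theorem}[{\cite[Corollary~1.4]{Bpol}}]\label{thm:bir}
There is $m=m(d,I)$ such that $|mN|$ defines a birational map whenever $N$ is a
nef and big integral divisor on a Calabi--Yau pair $(X,B)$ of dimension $d$
with $IB$ integral.
\end{theorem}

\begin{theorem}[Descent of nef divisors, {\cite[Theorem~1.2]{Bgen}}]
\label{thm:descent}
Given $k$, $I$ and $w$, there is an integer $r$ with the following property.
Let $(V',\Phi)$ be a log smooth lc pair of dimension $k$ with $I\Phi$ integral,
and let $M$ be a nef Cartier divisor. Suppose that $K_{V'}+\Phi+(k+2)M$ is big,
of volume at most $w$. Then there are a smooth variety $\bar V$ birational to
$V'$, a reduced simple normal crossing divisor $\bar\Sigma$ on it, and a very
ample divisor $\bar H$ with $\bar H^k\le r$, such that:
\begin{enumerate}
\item $\bar\Sigma$ contains the exceptional divisors of
$\bar V\dashrightarrow V'$ and the birational transform of $\Supp\Phi$;
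\item on a common resolution, the pullback of $M$ is the pullback of a divisor
$\bar M$ on $\bar V$, and $\bar H-\bar M$ is pseudo-effective.
\end{enumerate}
\end{theorem}

In \cite{Bgen} the couple $(\bar V,\bar\Sigma)$ lies in a bounded family and
$\bar H\le\bar\Sigma$, which gives the bound on $\bar H^k$.

\section{Finiteness Theorems}\label{sec:thms}

Section~\ref{sec:count} turns the linear bound into a non-vanishing statement.
Section~\ref{sec:moving} compares two ways of restricting the canonical class
to a moving subvariety, and Section~\ref{sec:transfer} uses the comparison to
reduce everything to subvarieties of bounded volume. These are treated in
Sections~\ref{sec:cartier} and~\ref{sec:weil}.

\subsection{From one section to many}\label{sec:count}

\begin{lemma}\label{lem:count}
Let $(Y,\Gamma,L)$ be a pointed triple of dimension $d$, and let
$\eta\in\Q_{>0}$. If $H(Y,\Gamma+D)\ne0$ for every effective $D\simq\eta L$,
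then
\[
L^d\le(d/\eta)^d\dim H(Y,\Gamma).
\]
\end{lemma}

\begin{proof}
Let $h=\dim H(Y,\Gamma)$. The functions in $H(Y,\Gamma)$ are regular outside
$\Supp\Gamma$. Choose $h$ points there such that no nonzero function in
$H(Y,\Gamma)$ vanishes at all of them. Suppose that $\eta^dL^d>hd^d$. For large
divisible $l$ the space $H^0(l\eta L)$ has dimension asymptotic to
$l^d\eta^dL^d/d!$, while multiplicity $ld$ at all $h$ points imposes
asymptotically at most $h(ld)^d/d!$ conditions. So some effective
$D\simq\eta L$ has multiplicity at least $d$ at each point. Blowing up the
points shows that every $f\in H(Y,\Gamma+D)\subseteq H(Y,\Gamma)$ vanishes at
each of them. Hence $H(Y,\Gamma+D)=0$, a contradiction.
\end{proof}

\subsection{Moving subvarieties}\label{sec:moving}

Let $V$ be a subvariety of a smooth variety $Y$. A \emph{ramification divisor}
for $V$ is an effective integral divisor
\[
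R\sim K_{V'}-K_Y|_{V'}
\]
on a model $V'$ of $V$. On a higher model $\rho\colon V''\to V'$ we replace $R$
by $\rho^*R+K_{V''/V'}$ without changing notation. With this convention, the
sub-pairs $(V',\Gamma|_{V'}-R)$ on the various models are crepant to each
other.

\begin{lemma}\label{lem:ram}
Let $\Sigma$ be a reduced simple normal crossing divisor on $Y$, possibly zero.
There is a countable union $Z\supseteq\Sigma$ of proper closed subsets of $Y$
such that every subvariety $V\not\subseteq Z$ has a ramification divisor $R$
for which $(V',\Sigma|_{V'}-R)$ is sub-lc.
\end{lemma}

\begin{proof}
Define $(Y,\Sigma)$ over a countable algebraically closed field $k_0\subset\C$,
and let $Z$ be the union of the proper closed subsets defined over $k_0$.
Spreading out $V$ gives a $k_0$-variety $T$, an irreducible $k_0$-subvariety
$\mathcal V\subseteq Y\times T$, and a $k_0$-generic point $t\in T(\C)$ with
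$\mathcal V_t=V$. As $V\not\subseteq Z$, the projection $\mathcal V\to Y$ is
dominant. The field $k_0(\mathcal V)$ is generated by $k_0(Y)$ and $k_0(T)$, so
it has a transcendence basis $u_1,\dots,u_s\in k_0(T)$ over $k_0(Y)$. Shrink
$T$ so that it is smooth and the $u_i$ are regular, and take a resolution
$\mathcal V'\to\mathcal V$ over $k_0$. We obtain a dominant, generically finite
morphism
\[
\varphi=(p,u)\colon\mathcal V'\to Y\times\mathbb A^s .
\]
Let $\mathcal R\ge0$ be the divisor of its Jacobian. Then
$K_{\mathcal V'}+p^*\Sigma-\mathcal R$ is the pullback of the log canonical
divisor of the lc pair $(Y\times\mathbb A^s,\Sigma\times\mathbb A^s)$. Such a
pullback multiplies log discrepancies by ramification indices
\cite[proof of Proposition~5.20]{KM}, so
$(\mathcal V',p^*\Sigma-\mathcal R)$ is sub-lc. We may choose $\mathcal V'$ so
that this boundary has simple normal crossing support. By generic smoothness,
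$V'=\mathcal V'_t$ and $R=\mathcal R|_{V'}$ have the required properties.
\end{proof}

The next lemma says that, when $c$ is small, the discriminant exceeds $-R$ only
by an effective divisor of small degree.

\begin{lemma}\label{lem:compare}
Let $Y$ be smooth, $0\le\Delta\simq cL$, and let $V$ be an exceptional centre
of $(Y,\Delta)$ of positive dimension with a ramification divisor $R$. On all
sufficiently high models $V'$,
\[
B_{V'}+R\ge0\qquad\text{and}\qquad B_{V'}+R+J_{V'}\simq cL .
\]
\end{lemma}

\begin{proof}
The equivalence follows from the definitions of $J_{V'}$ and $R$. Together with
Theorem~\ref{thm:subadj}, it shows that $-(B_{V'}+R)$ is nef over the
normalization of $V$. By the same theorem, the pushforward of $B_{V'}+R$ to the
normalization is effective. The negativity lemma \cite[Lemma~3.39]{KM} gives
$B_{V'}+R\ge0$.
\end{proof}

Given $Y$ and a nef and big divisor $L$, call a subvariety $V$ of dimension
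$k\ge1$ \emph{admissible} if $L^k\cdot V>0$, and either $V=Y$ or $V$ is an
exceptional centre of $(Y,\Delta)$ for some $0\le\Delta\simq cL$ with $c\le1$.
The number $L^k\cdot V$ is its \emph{volume}. We write $\Psi^+$ for the
positive part of a divisor $\Psi$.

\begin{lemma}\label{lem:volume}
Let $X$ be normal, $L$ nef and big on $X$, and $\Theta\ge0$ with
$K_X+\Theta\simq aL$, where $a\ge0$. Let $\pi\colon Y\to X$ be a resolution,
and write $K_Y+\Theta_Y=\pi^*(K_X+\Theta)$. Let $V\subseteq Y$ be admissible of
dimension $k$, contained neither in $\Supp\Theta_Y$ nor in the exceptional
locus. For a ramification divisor $R$ on a model $V'$, put
$\Psi=\Theta_Y|_{V'}-R$. Then for all $t\in\Q_{\ge0}$,
\[
\vol(K_{V'}+\Psi^++tL)\le(a+t+1)^k\,L^k\cdot V .
\]
\end{lemma}

\begin{proof}
Let $q\colon V'\to F$ be the map to the normalization $F$ of $\pi(V)$. Pushing
a divisor forward to $F$ does not decrease its volume, so it is enough to bound
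the volume of the Weil divisor $K_F+q_*\Psi^++tL$. This divisor does not change
when we pass to a higher model.

If $V=Y$, then $R=K_{V'/Y}$ and $q_*\Psi^+=\Theta$, and the claim is clear.
Otherwise let $\Delta\simq cL$ be as in the definition. It is the pullback of
$\pi_*\Delta$. So $\pi(V)$ is an exceptional centre of
$(X,\Theta+\pi_*\Delta)$, with discriminant $B'=B_{V'}+\Theta_Y|_{V'}$ and
moduli part $J_{V'}$. We have $q_*B'\ge0$ by Theorem~\ref{thm:subadj} and
$\Psi\le B'$ by Lemma~\ref{lem:compare}. Hence $q_*\Psi^+\le q_*B'$. For
rational $\varepsilon>0$ the nef and big divisor $J_{V'}+\varepsilon L$ is
$\Q$-linearly equivalent to some $G\ge0$, and
\[
K_F+q_*\Psi^++tL\ \le\ K_F+q_*B'+q_*G+tL\ \simq\ (a+c+\varepsilon+t)L .
\]
Let $\varepsilon$ tend to $0$.
\end{proof}

\subsection{Reduction to subvarieties of bounded volume}\label{sec:transfer}

Let $(Y,\Gamma,L)$ be a pointed triple and $\delta\in\Q_{>0}$. Call a
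subvariety $V\not\subseteq\Supp\Gamma$ \emph{$\delta$-central} if it has a
ramification divisor $R$ such that
\[
(V',\ \Gamma|_{V'}-R+G)\ \text{ is sub-klt for every effective }G\equiv\delta L .
\]
The condition does not depend on the model carrying $R$, because on a higher
model every $G\equiv\delta L$ is the pullback of its pushforward. For a
polytope $P$, the corresponding condition on $V=Y$ says that $-\delta P$ lies
in the interior of $P$.

\begin{proposition}\label{prop:transfer}
Fix $d$ and a function $\delta\colon\Z_{>0}\to\Q\cap(0,1]$. There is a constant
$C$ with the following property. Let $(Y,\Gamma,L)$ be a pointed triple of
dimension $d$, and let $Z\supseteq\Supp\Gamma$ be a countable union of proper
closed subsets. Suppose that, for every $v$, each admissible
$V\not\subseteq Z$ of volume at most $v$ is $\delta(v)$-central. Then
$L^d\le C\dim H(Y,\Gamma)$.
\end{proposition}

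\begin{proof}
Put $\delta_0=1$, and define successively for $k=1,\dots,d$
\[
t_k=\frac{\min(\delta_0,\dots,\delta_{k-1})}{8d},\qquad
v_k=\big\lceil(k/t_k)^k\big\rceil,\qquad \delta_k=\delta(v_k).
\]
Let $\eta=\frac14\min(\delta_0,\dots,\delta_d)$, and let $D\simq\eta L$ be
effective. By Lemma~\ref{lem:count} it suffices to show that
$H(Y,\Gamma+D)\ne0$.

\emph{Step 1: a centre of bounded volume.}
Adding a small ample divisor to $L$ gives an ample $A$ such that $A-L$ is ample
and $2L-A\simq G_0\ge0$. Choose a point $x$ outside $Z\cup\Supp(D+G_0)$. Start
with $V=Y$. As long as $k=\dim V\ge1$ and $L^k\cdot V>v_k$, we have
$(t_kA)^k\cdot V>k^k$, and we apply Theorem~\ref{thm:cut} with $t=t_k$. The
process ends with a subvariety $V\ni x$ of dimension $k$ such that $k=0$ or
$L^k\cdot V\le v_k$.

If $V=Y$, then $Y$ is $\delta_d$-central. So $(Y,\Gamma+D)$ is sub-klt, and
$1\in H(Y,\Gamma+D)$. Otherwise $V$ is exceptional at $x$ for some
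$0\le\Delta_0\simq\lambda A$ with $\lambda\le\sum_{j>k}t_j\le\delta_k/8$. Put
\[
\Delta=\Delta_0+\lambda G_0+D\ \simq\ cL,\qquad
c=2\lambda+\eta\le\delta_k/2 .
\]
Since $x\notin\Supp(D+G_0)$, the centre $V$ is exceptional at $x$ for
$(Y,\Delta)$ too, and $L|_V$ is big. Take a log resolution $\mu\colon W\to Y$
of $\Supp\Gamma\cup\Supp\Delta$, and write
\[
K_W+S+\Omega=\mu^*(K_Y+\Delta),\qquad \Xi=\Omega+\mu^*\Gamma .
\]
Here $S$ is the divisor from Section~\ref{sec:centres}. It is not a component
of $\Xi$.

\emph{Step 2: all coefficients of $\Xi|_S$ are less than $1$.}
A component of $\Xi|_S$ that dominates $V$ is cut out by a component of $\Xi$
whose image contains $x$. Its coefficient is less than $1$, because
$x\notin\Supp\Gamma$ and $V$ is exceptional at $x$. This settles the case
$k=0$.

Let $k\ge1$. Then $V$ is admissible, hence $\delta_k$-central with some
ramification divisor $R$. A divisorial valuation of $\C(S)$ restricts on
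$\C(V)$ to the trivial valuation or to a multiple of a divisorial one. So we
can choose the model $V'$ so high that each remaining component of $\Xi|_S$
dominates a prime divisor of $V'$, that $J_{V'}$ is nef, and that
Lemma~\ref{lem:compare} applies. The divisor $J_{V'}+(\delta_k-c)L$ is nef and
big, so it is $\Q$-linearly equivalent to some $G_1\ge0$. By
Lemma~\ref{lem:compare}, the divisor $G=B_{V'}+R+G_1$ is effective and
$G\equiv\delta_kL$. As $V$ is $\delta_k$-central, the coefficients of
\[
B_{V'}+\Gamma|_{V'}\ \le\ \Gamma|_{V'}-R+G
\]
are less than $1$. The left side is the discriminant of $(S,\Xi|_S)$. Hence
the threshold $t_P$ of this sub-pair is positive for every prime divisor
$P\subset V'$. This forces every component of $\Xi|_S$ that dominates $P$ to
have coefficient less than $1$.

\emph{Step 3: lifting the constant function.}
We have $K_W+S+\Xi\simq-(1-c)L$, and therefore
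\[
\lceil-\Xi\rceil-S\ \simq\ K_W+\{\Xi\}+(1-c)L .
\]
By Kawamata--Viehweg vanishing, the restriction map
\[
H^0(W,\lceil-\Xi\rceil)\longrightarrow H^0(S,\lceil-\Xi\rceil|_S)
\]
is surjective. The divisor $\lceil-\Xi\rceil|_S=\lceil-\Xi|_S\rceil$ is
effective by Step~2. So the function $1$ on $S$ lifts to a nonzero
$f\in H^0(W,\lceil-\Xi\rceil)$.

The boundary on $W$ crepant to $(Y,\Gamma+D)$ is $S+\Xi-\mu^*(\Delta-D)$. Its
coefficient along $S$ is at most $0$, since $Y$ is smooth and $\Gamma+D$
vanishes near $x$. Thus this boundary is at most $\Xi$, and
$f\in H(Y,\Gamma+D)$ by~\eqref{eq:H}.
\end{proof}

To verify the hypothesis we use the following observation. Let $\bar V$ be
smooth of dimension $k$, let $\bar H$ be very ample, and let $\bar\Sigma$ be a
reduced simple normal crossing divisor. For $\bar G\ge0$,
\begin{equation}\label{eq:klt}
\bar G\cdot\bar H^{k-1}<\tfrac1I\quad\Longrightarrow\quad
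\big(\bar V,(1-\tfrac1I)\bar\Sigma+\bar G\big)\text{ is klt.}
\end{equation}
Indeed, $I\bar G$ has multiplicity less than $1$ at every point, so
$(\bar V,I\bar G)$ is klt. The boundary in \eqref{eq:klt} is a convex
combination of $I\bar G$ and the lc boundary $\bar\Sigma$.

\subsection{Adjoint line bundles}\label{sec:cartier}

\begin{proof}[Proof of Theorem~\ref{thm:adjoint}]
Choose $0\le\Theta\simq aL-K_X$ and $E\in|K_Y+L|$. Then $(Y,-E,L)$ is a pointed
triple with $H(Y,-E)=H^0(Y,E)$. Let $Z$ be the set from Lemma~\ref{lem:ram} for
$\Sigma=0$, enlarged by $\Supp E$, by $\Supp\Theta_Y$ and by the exceptional
locus of $\pi$.

Let $V\not\subseteq Z$ be admissible, of dimension $k$ and volume at most $v$,
and let $R$ be a ramification divisor on a model $V'$. For $t\ge1$ the number
$h^0(K_{V'}+tL)=\chi(K_{V'}+tL)$ is a polynomial in $t$ of degree $k$. It is
therefore nonzero for some $t\le k+1$, so $K_{V'}+(k+2)L$ is big. By
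Lemma~\ref{lem:volume} its volume is at most $(a+k+3)^kv$.

Apply Theorem~\ref{thm:descent} with $\Phi=0$ and $M=L$. The resulting number
$r$ can be taken to depend only on $d$, $a$ and $v$. After passing to a higher
model we have a birational morphism $\rho\colon V'\to\bar V$ with
$L=\rho^*\bar M$. Put $\delta=1/(2r)$, and let $G\equiv\delta L$ be effective.
The divisor $E'=E|_{V'}+R$ is effective, and
\[
K_{V'}-E'+G\equiv-(1-\delta)L
\]
is numerically trivial over $\bar V$. Hence $(V',G-E')$ is crepant to
$(\bar V,\rho_*G-\rho_*E')$. Since
$\rho_*G\cdot\bar H^{k-1}\le\delta\bar H^k<1$, this sub-pair is sub-klt by
\eqref{eq:klt} with $I=1$. So $V$ is $\delta$-central, and
Proposition~\ref{prop:transfer} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:antinef}]
The divisors $L'=L-K_X$ and $L'-K_X$ are ample. Theorem~\ref{thm:adjoint} for
$L'$ and $a=1$ gives $(L-K_X)^d\le Cn$. As $L$ and $-K_X$ are nef, this bounds
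$L^d$ and $|K_X\cdot L^{d-1}|$. Polarized manifolds for which these two numbers
are bounded form a bounded family, by Koll\'ar and Matsusaka \cite{KMat}.
\end{proof}

\subsection{Weil divisors on Calabi--Yau pairs}\label{sec:weil}

Here the Cartier index of the polarization is not bounded in advance, so
Theorem~\ref{thm:descent} does not apply to it. We apply it to the moving part
of a multiple instead, and we use that $K_X+B$, being trivial, descends to
every model.

\begin{proof}[Proof of Theorem~\ref{thm:CY}]
\emph{Step 1: reduction to nef $N$.}
We may assume that $N\ge0$ and, after a small modification, that $X$ is
$\Q$-factorial. For small $\varepsilon>0$ the pair $(X,B+\varepsilon N)$ is
klt, with big log canonical divisor $\simq\varepsilon N$. So it has a minimal
model $X\dashrightarrow X'$ \cite{BCHM}. The pushforward $N'$ is integral, nef
and big. On a common resolution, the pullback of $N$ is that of $N'$ plus an
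effective divisor exceptional over $X'$. Thus $h^0(lN)=h^0(lN')$ for all
$l\ge1$. The pair $(X',B')$ is crepant to $(X,B)$, so it is again a
Calabi--Yau pair of denominator $I$. Hence we may assume that $N$ is nef.

Let $m$ be as in Theorem~\ref{thm:bir}. The image of $X$ under $|mN|$ is a
nondegenerate $d$-fold of degree at most $\vol(mN)$. So $\vol(mN)\ge1$, and
\[
h^0(N)\le h^0(mN)\le\vol(mN)+d\le(d+1)m^d\vol(N).
\]
This is the right inequality.

\emph{Step 2: the pointed triple.}
Let $\pi\colon Y\to X$ be a log resolution of $(X,B)$ on which the moving part
$M$ of $|mN|$ is free. Put $L=\pi^*N\ge0$ and $K_Y+B_Y=\pi^*(K_X+B)$. Then $M$
is a nef and big Cartier divisor, and $mL-M$ is $\Q$-linearly equivalent to
some $G_0\ge0$. With $\Gamma=B_Y-L$ we get a pointed triple $(Y,\Gamma,L)$. If
$0\ne f\in H(Y,\Gamma)$, then $B-N-\dv f$ has coefficients less than $1$ on
$X$, so the integral divisor $N+\dv f$ is effective. Therefore
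\[
\dim H(Y,\Gamma)\le h^0(X,N).
\]

Let $\Sigma=\sum\Sigma_i$ be the support of $B_Y$, and write
$B_Y=\sum(1-a_i)\Sigma_i$ with $a_i>0$. Take $Z$ from Lemma~\ref{lem:ram}.
Enlarge it by the supports of $L$ and $G_0$, by the exceptional locus of $\pi$,
and by a proper closed set outside of which $|M|$ is an embedding. Let
$V\not\subseteq Z$ be admissible, of dimension $k$ and volume at most $v$. By
Proposition~\ref{prop:transfer}, it remains to show that $V$ is
$\delta$-central for some $\delta$ depending only on $d$, $I$ and $v$.

\emph{Step 3: the boundary on $V$.}
Take $R$ from Lemma~\ref{lem:ram} and put $\Psi=B_Y|_{V'}-R$, so that
$K_{V'}+\Psi\simq0$. We claim that on every model carrying $R$,
\begin{equation}\label{eq:coeff}
\text{the positive coefficients of $\Psi$ lie in }
\{\tfrac1I,\dots,\tfrac{I-1}I\}.
\end{equation}
Let $P$ be a prime divisor. Let $1-e$ be its coefficient in $\Sigma|_{V'}-R$,
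and let $w_i$ be its coefficient in $\Sigma_i|_{V'}$. The numbers $e$ and $w_i$
are nonnegative integers, and $e\ge1$ if all $w_i$ vanish. The coefficient of
$P$ in $\Psi$ is
\[
1-e-\sum a_iw_i<1 .
\]
If it is positive, then $a_i<1$ whenever $w_i\ne0$, and these $a_i$ lie in
$\frac1I\Z$. This proves \eqref{eq:coeff}.

\emph{Step 4: a bounded model.}
Choose $V'$ so that $\Psi$ has simple normal crossing support. The restriction
of $M$ to $V'$, again denoted by $M$, is nef, big and Cartier. As in
Section~\ref{sec:cartier}, the divisor $K_{V'}+\Psi^++(k+2)M$ is big. By
Lemma~\ref{lem:volume} with $\Theta=B$ and $a=0$, its volume is at most
\[
\vol\big(K_{V'}+\Psi^++(k+2)mL\big)\le\big((k+2)m+1\big)^kv .
\]
Apply Theorem~\ref{thm:descent} with $\Phi=\Psi^+$. The number $r$ can be taken
to depend only on $d$, $I$ and $v$. Pass to a higher model, again called $V'$,
with a birational morphism $\rho\colon V'\to\bar V$. By \eqref{eq:coeff} and
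part (1) of Theorem~\ref{thm:descent},
\[
\rho_*\Psi\le(1-\tfrac1I)\bar\Sigma .
\]
Since $K_{V'}+\Psi\simq0$, the sub-pair $(V',\Psi)$ is crepant to
$(\bar V,\rho_*\Psi)$.

The divisor $\bar M$ is integral, nef and big, so $\bar M^k\ge1$. Also
$\bar M^{k-1}\cdot\bar H\le\bar H^k\le r$. By Siu's inequality
\cite[Theorem~2.2.15]{Laz}, the divisor $s\bar M-\bar H$ is big for $s=dr+1$.
Hence $smL-\rho^*\bar H$ is pseudo-effective on $V'$. As $L$ and $\rho^*\bar H$
are nef,
\[
L\cdot(\rho^*\bar H)^{k-1}\le(sm)^{k-1}\,L^k\cdot V\le(sm)^dv .
\]

\emph{Step 5: conclusion.}
Let $\delta=1/(2I(sm)^dv)$, and let $G\equiv\delta L$ be effective on $V'$.
Then $\rho_*G\cdot\bar H^{k-1}<1/I$, so $(\bar V,\rho_*\Psi+\rho_*G)$ is
sub-klt by \eqref{eq:klt}. Because $G$ is nef, the negativity lemma gives
$G\le\rho^*\rho_*G$. Thus $(V',\Psi+G)$ is sub-klt. Finally,
$\Gamma|_{V'}-R=\Psi-L|_{V'}\le\Psi$. So $V$ is $\delta$-central.
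\end{proof}

\section{Examples and Comments}\label{sec:comments}

\subsection{The hypotheses}

\begin{example}\label{ex:kummer}
Let $A$ be an abelian surface with a symmetric line bundle $\mathcal L$ that
defines a principal polarization. Of the two lifts of the involution $-1$ to
$\mathcal L$, choose the one that acts by $-1$ on the line $H^0(A,\mathcal L)$.
The invariant direct image of $\mathcal L$ defines an ample Weil divisor $N_1$
without sections on the singular Kummer surface $X_1=A/\pm1$. Let $N_2$ be a
divisor of degree $l\ge1$ on an elliptic curve $X_2$. The threefold
$X_1\times X_2$ is canonical and has trivial canonical class. The sum of the
pullbacks of $N_1$ and $N_2$ is ample, has volume $3l$, and has no sections.
\end{example}

\begin{example}\label{ex:triangle}
For an integer $l\ge1$ consider the triangle
\[
\{(x,y)\in\mathbb R^2\mid 2ly\le x\le3ly,\ x\le l\}.
\]
Its inequalities have primitive normals and integral constants, so it defines
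an ample integral Weil divisor $N$ on a toric surface $X$. The origin is its
only lattice point and its area is $l/12$. Hence $h^0(N)=1$ and
$\vol(N)=l/6$. Like every projective toric variety, $X$ has a boundary $B$ that
makes $(X,B)$ a Calabi--Yau pair. So the constant in Theorem~\ref{thm:CY} has
to depend on $I$.
\end{example}

\subsection{Comments}

The constants are not explicit, since those of Theorems~\ref{thm:bir}
and~\ref{thm:descent} are not. In Theorem~\ref{thm:adjoint} the constant must
grow at least doubly exponentially with $d$, because of the simplices of Zaks,
Perles and Wills \cite{ZPW}. Birkar's work rests on the boundedness of Fano
varieties, whose proof uses the toric case. So our argument is not an
independent proof of Hensley's theorem.

The preprint \cite{Index} announces a proof of the index conjecture: for fixed
dimension and a fixed finite set of rational coefficients, a bounded multiple
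of $K_X+B$ is linearly trivial. We have not used this. Granting it, the
constant in Theorem~\ref{thm:CY} depends only on $d$ and the coefficient set of
$B$. In particular it then depends only on $d$ for all klt Calabi--Yau
varieties.

\subsection{Questions}

Our method multiplies sections but does not produce the first one, so it says
nothing on whether an ample line bundle on a Calabi--Yau manifold has a
section. We also leave two extensions open. Can the denominator in
Theorem~\ref{thm:CY} be replaced by a positive lower bound for the log
discrepancies? Can the constant in Theorem~\ref{thm:adjoint} be chosen
independently of $a$?

\end{document}
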